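\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\G}{\Gamma}
\newcommand{\bk}{\backslash}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\leg}[2]{\left(\tfrac{#1}{#2}\right)}
\DeclareMathOperator{\SO}{SO}
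\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator*{\Res}{Res}

\title[Quantum unique ergodicity for Eisenstein series]{Quantum unique ergodicity for Eisenstein series on hyperbolic manifolds of higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove quantum unique ergodicity for the Eisenstein series attached to the light cone of any rational quadratic form of signature $(n+1,1)$ with $n\geq 3$. When the group of integer points has one cusp this is its usual Eisenstein series. The result is unconditional, and it extends to every dimension the theorems of Luo--Sarnak, Jakobson and Koyama in dimensions two and three. The mass of a compact set grows like $2\log t$ in odd dimensions and like $3\log t$ in even ones.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
The subject of this paper is the distribution of the mass of unitary Eisenstein series on a non-compact arithmetic quotient $\G\bk\bH^{n+1}$ of hyperbolic space. For $n=1$ and $\G=\SL_2(\Z)$, Luo and Sarnak \cite{LS95} showed that $|E(\frac12+it,z)|^2/\log t$ converges weakly to a constant as $t\to\infty$, and Jakobson \cite{Jak94} lifted their result to phase space. This is the counterpart, for the continuous spectrum, of the quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS94}. For $n=2$ equidistribution was proved by Koyama \cite{Koy00} for Bianchi groups of class number one (see also \cite{PS01}), and recently by Kim and Lee \cite{KL26} for all Bianchi groups. There are versions for Hilbert modular groups \cite{Tru11} and for degenerate Eisenstein series on general linear groups \cite{Zha19}, but we know of no such theorem on a hyperbolic manifold of dimension four or more. Here we prove one in each of these dimensions.

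\begin{rem}
The proofs in dimensions two and three expand the test function spectrally, write the resulting triple products in terms of $L$-functions, and apply subconvexity. No such expression for the triple products is available when $n\geq3$. For cusp forms there is a different approach through measure rigidity \cite{Lin06}, which in dimension four was recently completed for the Pitale lifts by de Faveri and Shem-Tov \cite{dFST26}. Our argument uses neither a spectral expansion nor measure rigidity.
\end{rem}

Throughout, $n\geq 3$ and $Q$ is a rational quadratic form of signature $(n+1,1)$, with bilinear form $(v,v')=Q(v+v')-Q(v)-Q(v')$. We realize $\bH^{n+1}$ as one sheet of the hyperboloid $Q=-1$ and write $\mu$ for its volume measure. For each prime $p$ fix a compact open set $\cC_p$ of primitive vectors in $\Z_p^{n+2}$ which is stable under $\Z_p^\times$, and which contains all primitive vectors for almost every $p$. Let $\cC$ be the set of vectors $v\in\Z^{n+2}$ that lie in every $\cC_p$ and satisfy $Q(v)=0$ and $(v,z)<0$ for $z\in\bH^{n+1}$. We assume that $\cC$ is nonempty, and let $\G\leq\SO^+_Q(\Z)$ be the congruence subgroup preserving all the $\cC_p$. In the basic example $\cC$ consists of all primitive points on the positive light cone, and $\G=\SO_Q^+(\Z)$. For $\Re(s)>n$ put
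\begin{equation}\label{e:E}
E(s,z)=\sum_{v\in\cC}|(v,z)|^{-s}.
\end{equation}
Apart from the normalization and the congruence conditions, this is the \emph{light-cone Eisenstein series} of Kelmer and Yu \cite{KY23}. The set $\cC$ is a finite union of $\G$-orbits. Each orbit represents a cusp, and contributes to \eqref{e:E} the Eisenstein series of that cusp multiplied by $c^s$ for some $c>0$. By the general theory (see \cite[Section 4]{Sod12}), $E(s,z)$ continues meromorphically, is holomorphic on $\Re(s)=\frac n2$, and has a positive constant residue
$$\omega=\Res_{s=n}E(s,z).$$

\subsection{Equidistribution of mass}
Let $\kappa=2$ if $n$ is even and $\kappa=3$ if $n$ is odd.

\begin{Thm}\label{t:main}
There is $\delta>0$ such that for every $\phi\in C_c^\infty(\G\bk\bH^{n+1})$, as $t\to\infty$,
$$\int_{\G\bk\bH^{n+1}}\phi(z)\,|E(\tfrac n2+it,z)|^2\dd\mu(z)=\kappa\,\omega\log t\int_{\G\bk\bH^{n+1}}\phi\dd\mu+O_\phi\big((\log t)^{1-\delta}\big).$$
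\end{Thm}

If $\cC$ is a single orbit then $E(s,z)=c^sE_\infty(s,z)$, where $E_\infty$ is the Eisenstein series of one cusp, scaled to have residue $\mu(\G\bk\bH^{n+1})^{-1}$ at $s=n$. We thus get the exact analogue of the theorem of Luo and Sarnak.

\begin{Cor}\label{c:cusp}
If $\G$ is transitive on $\cC$, then for every compact Jordan measurable set $X\subset\G\bk\bH^{n+1}$,
$$\lim_{t\to\infty}\frac{1}{\log t}\int_X|E_\infty(\tfrac n2+it,z)|^2\dd\mu(z)=\kappa\,\frac{\mu(X)}{\mu(\G\bk\bH^{n+1})}.$$
\end{Cor}

\begin{rem}
The corollary applies whenever $\SO_Q^+(\Z)$ has one cusp. This is so for $v_1^2+\dots+v_{n+1}^2-v_{n+2}^2$ with $n\leq7$, and for the even unimodular form of signature $(9,1)$. In these cases it also applies, at any level, to the cusp at infinity of the subgroup that fixes the corresponding isotropic line modulo the level. When $\cC$ consists of several orbits, Theorem \ref{t:main} concerns the combination \eqref{e:E}. We do not prove equidistribution for its individual terms, whose Fourier coefficients in general have no Euler product.
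\end{rem}

\begin{rem}
In dimensions two and three the constant is $2$. The value $3$ reflects the fact that, for odd $n\geq3$, the relevant Fourier coefficients are quadratic Dirichlet $L$-values of analytic conductor about $t^3$. As a check, the scattering coefficient $\Phi_n$ computed in \cite{KY23} satisfies $-\Phi_n'/\Phi_n(\frac n2+it)\sim\kappa\log t$. So in the one-cusp case Corollary \ref{c:cusp} accounts for all of the mass given by the Maass--Selberg relation.
\end{rem}

\subsection{Microlocal limits}
Write $E_t(z)=E(\frac n2+it,z)$. A \emph{semiclassical measure} of these functions is a Radon measure on the cotangent bundle which is the limit, along some sequence $t\to\infty$, of the distributions $\sigma\mapsto(\log t)^{-1}\langle\mathrm{Op}_{1/t}(\sigma)E_t,E_t\rangle$ on compactly supported symbols. We normalize the Liouville measure on the unit cotangent bundle so that it projects to $\mu$. The analogue of Jakobson's theorem is as follows.

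\begin{Thm}\label{t:micro}
The only semiclassical measure of the functions $E_t$ is $\kappa\omega$ times the Liouville measure.
\end{Thm}

\subsection{Shifted convolution sums}
Both theorems come from a property of the Fourier coefficients $a_t(\lambda)$ of $E_t$, which are indexed by the nonzero vectors of a lattice $\Lambda^*\subset\R^n$ (see \eqref{e:fourier}; we put $a_t(0)=0$).

\begin{Thm}\label{t:shift}
There is $\delta>0$ such that for every nonzero $h\in\Lambda^*$ and all large $t$,
$$\sum_{|\lambda|\leq t}|a_t(\lambda)|^2\asymp t^n\log t,\qquad\text{while}\qquad \sum_{|\lambda|\leq t}|a_t(\lambda)a_t(\lambda+h)|\ll t^n(\log t)^{1-\delta}.$$
\end{Thm}

The reason is the following. If $\lambda$ is drawn with probability proportional to $|a_t(\lambda)|^2$, its residues modulo different primes are nearly independent, and each of them is slightly biased. Translation by $h$ destroys the bias. Since $\sum 1/p$ diverges, the small biases add up and make this probability measure almost singular to its translate, as in Kakutani's theorem on product measures \cite{Kak48}.

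\begin{rem}
The idea of proving equidistribution by bounding shifted convolution sums in absolute value is due to Holowinsky \cite{Hol10}. For coefficients governed by central $L$-values it was carried out, under the generalized Riemann hypothesis, by Lester and Radziwi\l\l{} \cite{LR20} and by J\"a\"asaari, Lester and Saha \cite{JLS24}. That weighting by $L$-values shifts the mean of a sum over primes is familiar from the weighted central limit theorems of \cite{Faz19,BELP21}. Our argument is unconditional because it never estimates a moment involving two different coefficients. It needs only the second moment of $a_t(\lambda)$ in residue classes.
\end{rem}

\subsection{Outline of paper}
Section \ref{s:prelim} fixes coordinates and collects the results we quote. In section \ref{s:fourier} we factor the Fourier coefficients and study their local factors. In section \ref{s:appl} we state a formula for the second moment of the coefficients, and deduce the theorems above from it. That formula is proved in section \ref{s:calc}.

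\section{Preliminaries}\label{s:prelim}
\subsection{Notation and conventions}
The parameter $t$ is large and positive. The letter $\e$ denotes an arbitrarily small positive number and $C$ a sufficiently large constant, and both may change from line to line. Constants may depend on $Q$, on the family $(\cC_p)$ and on $\e$, but not on $t$ or on a varying prime. We write $e(x)=e^{2\pi ix}$, and $e_p(x)=e(\{x\}_p)$ for the standard character of $\Q_p$. The $p$-adic valuation is $v_p$, and $L_p$ is the Euler factor of $L$ at $p$. The Mellin transform is $\tilde w(s)=\int_0^\infty w(x)x^{s-1}\dd x$. For odd $c$ we let $\epsilon_c=1$ or $i$ according as $c\equiv1$ or $3\pmod 4$.

\subsection{Coordinates and measures}\label{s:coord}
Fix $\be\in\cC$ and a rational isotropic vector $\bff$ with $(\be,\bff)=-1$. On the orthogonal complement $W\subset\Q^{n+2}$ of $\be$ and $\bff$ the form $Q$ is positive definite. We identify $W\otimes\R$ with $\R^n$ so that $Q(x)=|x|^2=x\cdot x$. Put
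$$\bv(x)=Q(x)\be+x+\bff,\qquad z(x,y)=y^{-1}\bv(x)+y\be .$$
Then $(x,y)\in\R^n\times\R^+$ are upper half space coordinates, with $\dd\mu=y^{-n-1}\dd x\dd y$, and
\begin{equation}\label{e:pair}
|(\be,z)|=y^{-1},\qquad |(\bv(x'),z)|=y^{-1}(|x-x'|^2+y^2).
\end{equation}
The translation $x\mapsto x+b$ is induced by a unipotent element of $\SO_Q$ whose entries are polynomials in $b$. Fix a lattice $\Lambda\subset W$ such that for every $p$ the translations by $\Lambda_p=\Lambda\otimes\Z_p$ preserve $\cC_p$. Let $V$ be its covolume, $\Delta=V^2$ its Gram determinant, and $\Lambda^*$ its dual for the dot product. We write $W_p=W\otimes\Q_p$, and give $\Omega_p=\Lambda^*\otimes\Z_p$ its Haar probability measure.

Choose an integer $N_0\geq1$ such that $N_0\Delta$ is a rational square and the form
$$q=N_0Q$$
is integral on $\Lambda^*$. Choose a square-free integer $N$ such that for every $p\nmid N$ the following hold: $p\nmid 2N_0$, $\Lambda_p=\Omega_p$, $\Z_p^{n+2}=\Z_p\be\oplus\Lambda_p\oplus\Z_p\bff$, and $\cC_p$ contains all primitive vectors.

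\subsection{Quadratic characters and $L$-functions}
For $j\in\Q^\times$ let $\chi_j$ be the primitive character attached to $\Q(\sqrt j)$, which is trivial if $j$ is a square. For even $n$ we put $\chi_W=\chi_{(-1)^{n/2}\Delta}$. For odd $n$ we put $m^*=(-1)^{(n-1)/2}m$.

For a fixed Dirichlet character $\chi$ and large $|\tau|$, the Vinogradov--Korobov estimates (see \cite{Kha24}) give $1/L(1+i\tau,\chi)\ll|\tau|^\e$ and
\begin{equation}\label{e:VK}
\frac{L'}{L}(\sigma+i\tau,\chi)\ll(\log|\tau|)^{3/4}\qquad\text{for }\sigma\geq1-(\log|\tau|)^{-3/4}.
\end{equation}
We will use the set of primes
$$\cP=\big\{p:(\log t)^{3/4}<\log p\leq(\log t)^{7/8}\big\},\qquad \cL:=\sum_{p\in\cP}\frac1p=\tfrac18\log\log t+O(1).$$
Since $\sum_{p\leq x}\chi(p)p^{-1-i\tau}=\log L(1+\frac1{\log x}+i\tau,\chi)+O(1)$, integrating \eqref{e:VK} gives
\begin{equation}\label{e:primes}
\sum_{p\in\cP}\frac{\chi(p)\cos(t\log p)}{p}=O(1),\qquad \sum_{p\in\cP}\frac{2\cos^2(t\log p)}{p}=\cL+O(1).
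\end{equation}
We also need Burgess's bound \cite{Bur63} for a non-principal character $\chi$ modulo $D$,
\begin{equation}\label{e:burgess}
\sum_{b\leq x}\chi(b)\ll x^{1/2}D^{3/16+\e},
\end{equation}
and the following standard consequence of the quadratic large sieve.

\begin{Lem}\label{l:sieve}
Let $\psi$ be a character modulo $r$, let $\frac12\leq\sigma\leq\frac34$, and let $T=1+|\tau|$. Then
$$\sum_{0<|j|\leq J}|L(\sigma+i\tau,\psi\chi_j)|^2\ll r^C(JT)^\e\big(J+(JT)^{1/2}\big).$$
\end{Lem}
\begin{proof}
Heath-Brown's inequality \cite[Corollary 2]{HB95} says that, with $\chi$ running over the real primitive characters of conductor at most $J$,
$$\sum_\chi\Big|\sum_{a\leq X}c_a\chi(a)\Big|^2\ll(JX)^\e(J+X)\sum_{aa'=\square}|c_ac_{a'}|.$$
Write $j=j_0j_1k^2$ with $j_0\mid 2r$, and with $j_1>0$ square-free and prime to $2r$. Fix $j_0$, $k$ and $j_1\bmod4$. Up to Euler factors at $p\mid2r$, the approximate functional equation bounds the $L$-value by two sums of length $\ll r^C(JT/k^2)^{1/2+\e}$ with coefficients $O(a^{-1/2})$. Separate the conductor from $a$ by Mellin inversion, apply the inequality, and sum over $k$.
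\end{proof}

For odd $c$ define $G_j(c)$ by $\epsilon_cG_j(c)=\sum_{x\bmod c}\leg xce(jx/c)$. These sums are evaluated in \cite[Lemma 2.3]{Sou00}. They are multiplicative in $c$. Moreover, $G_0(c)=\varphi(c)$ if $c$ is a square and $G_0(c)=0$ otherwise, while for $j\neq0$
\begin{equation}\label{e:gauss}
G_j(p)=\leg jp\sqrt p,\qquad |G_j(c)|\leq \sqrt{c\gcd(j,c)},\qquad G_j(p^i)=0\ \text{ for } i\geq v_p(j)+2 .
\end{equation}
For $\gcd(c,2r)=1$ and a Schwartz function $f$, Poisson summation reads
\begin{equation}\label{e:poisson}
\sum_{x\equiv x_0\ (r)}\leg xcf\Big(\frac xX\Big)=\frac{X\epsilon_c}{rc}\leg rc\sum_{j\in\Z}e\Big(\frac{jx_0\bar c}{r}\Big)G_j(c)\,\hat f\Big(\frac{jX}{rc}\Big).
\end{equation}

\subsection{Representation numbers}
Let $G$ be a locally constant function on $\{\lambda\in\Omega_p:q(\lambda)\neq0\}$. Its \emph{local density} $\beta_p(G;\cdot)$ is the locally constant function on $\Z_p\setminus\{0\}$ determined by
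$$\int_{\Omega_p}G(\lambda)f(q(\lambda))\dd\lambda=\int_{\Z_p}\beta_p(G;m)f(m)\dd m .$$
In the same way we define $c_0>0$ by $V\int_{\R^n}f(q(\xi))\dd\xi=c_0\int_0^\infty f(x)x^{n/2-1}\dd x$. For $p\nmid N$ and $v_p(m)\leq1$, counting nonzero solutions modulo $p$ gives
\begin{equation}\label{e:beta}
\beta_p(1;m)=\begin{cases}(1-p^{1-n})L_p(\frac{n-1}2,\chi_{m^*})&n\text{ odd},\\ 1+O(p^{v_p(m)-2})&n\text{ even},\end{cases}
\end{equation}
and for even $n$ this number depends only on $v_p(m)$.

\begin{Lem}\label{l:rep}
Let $N\mid r$, and let $G=\prod_{p\mid r}G_p$ be a function on $\Lambda^*/r\Lambda^*$ with $|G|\leq1$. Put $G_p=1$ for $p\nmid r$. Suppose that $m=\nu m'$, where $\nu\mid r$ and $m'>1$ is square-free and prime to $r$. Then
$$\sum_{\substack{\lambda\in\Lambda^*\\ q(\lambda)=m}}G(\lambda)=c_0m^{n/2-1}\Big(\prod_p\beta_p(G_p;m)+O(r^Cm^{-1/20})\Big).$$
\end{Lem}
\begin{proof}
The series $\sum G(\lambda)e(q(\lambda)\tau)$ is a modular form of weight $n/2$ for $\G_1(r')$, for some $r'\mid r^C$. By Siegel's theorem with congruence conditions \cite{vdB49,Shi04}, it is the sum of an Eisenstein series whose coefficients are the stated main terms and a cusp form $f$. The theta series grows polynomially in $r$ and in the height at every cusp, and cusp forms decay exponentially above height $r^C$. As $f$ is the cuspidal projection of the theta series, it follows that $\|f\|\ll r^C$.

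Decompose $f$ by nebentypus. For $n\geq4$, the Petersson formula and the Weil--Sali\'e bound show that its $m$th coefficient is $\ll r^Cm^{(n-1)/4+\e}$, which suffices. For $n=3$, unary theta series do not contribute, because $m'>1$. For a form $f$ of weight $3/2$, level $r'$ and any character which is orthogonal to them, \cite[Corollary 2]{BH08} bounds the $m$th coefficient by $O\big(\|f\|(r'\gcd(m,r'^\infty))^Cm^{7/16+\e}\big)$. This also suffices. (The first savings of this kind are due to Iwaniec and Duke, and any power saving that is polynomial in the level would do here.)
\end{proof}

\section{The Fourier expansion}\label{s:fourier}
For the form $v_1^2+\dots+v_{n+1}^2-v_{n+2}^2$ the Fourier coefficients were computed exactly in \cite{KY23}. At the primes not dividing $N$ we repeat that calculation for a general form. At the other primes we need only qualitative information and a Plancherel identity.

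\subsection{Euler product expansion}
For $x\in W_p$ let $H_p(x)=p^k$ if $p^k\bv(x)\in\cC_p$, and let $H_p(x)=\infty$ if there is no such $k\in\Z$. This function is $\Lambda_p$-periodic and bounded away from zero. The vectors of $\cC\setminus\{\be\}$ are the multiples $\bv(x)\prod_pH_p(x)$, with $x\in W$ such that the product is finite. By \eqref{e:pair} and Poisson summation over $\Lambda$,
$$E(s,z)=y^s+\frac1V\sum_{\lambda\in\Lambda^*}Z(s,\lambda)e(\lambda\cdot x)\int_{\R^n}\frac{y^se(-\lambda\cdot\xi)}{(|\xi|^2+y^2)^s}\dd\xi ,$$
where $Z(s,\lambda)=\prod_pZ_p(s,\lambda)$ and
$$Z_p(s,\lambda)=\sum_{x\in W_p/\Lambda_p}H_p(x)^{-s}e_p(-\lambda\cdot x),\qquad \lambda\in\Omega_p.$$
Write $E_t(z)=\sum_\lambda E_{t,\lambda}(y)e(\lambda\cdot x)$. Evaluating the integral and continuing analytically, we get for $\lambda\neq0$
\begin{equation}\label{e:fourier}
E_{t,\lambda}(y)=\frac{2\pi^{n/2+it}|\lambda|^{it}}{V\,\G(\frac n2+it)}\,a_t(\lambda)\,y^{n/2}K_{it}(2\pi|\lambda|y),\qquad a_t(\lambda):=Z(\tfrac n2+it,\lambda).
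\end{equation}
The scattering matrix is unitary on the critical line, so $E_{t,0}(y)\ll y^{n/2}$. Taking the residue of the constant term gives
\begin{equation}\label{e:omega}
\omega=\frac{\pi^{n/2}\G(\frac n2)}{V\,\G(n)}\,\rho,\qquad \rho:=\Res_{s=n}Z(s,0).
\end{equation}

\subsection{The local factors}
For $\lambda\in\Omega_p$ we write $m=q(\lambda)$ and $\alpha=v_p(m)$, and we let $\ell$ be the largest integer with $\lambda\in p^\ell\Omega_p$. Thus $2\ell\leq\alpha$.

\begin{Lem}\label{l:local}
Let $\lambda\in\Omega_p$ with $m\neq0$.
\begin{enumerate}
\item[(i)] The function $Z_p(s,\lambda)$ is a Laurent polynomial in $p^{-s}$. It is constant on $\lambda+p^{\alpha+C}\Omega_p$, and $Z_p(\frac n2+it,\lambda)\ll(\alpha+1)p^{\ell(n/2-1)}$.
\item[(ii)] If $p\nmid N$ and $\alpha\leq1$, then
$$\frac{Z_p(s,\lambda)}{1-p^{-s}}=\begin{cases}(1-\chi_W(p)p^{n/2-1-s})(1+\chi_W(p)p^{n/2-s})^\alpha&n\text{ even},\\ (1-p^{n-1-2s})L_p(s-\frac{n-1}2,\chi_{m^*})&n\text{ odd}.\end{cases}$$
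\end{enumerate}
Moreover, for every $t$,
\begin{equation}\label{e:planch}
\prod_p\Big(1-\frac1p\Big)\int_{\Omega_p}|Z_p(\tfrac n2+it,\lambda)|^2\dd\lambda=\rho.
\end{equation}
\end{Lem}
\begin{proof}
In the proof we also allow $\lambda=0$, with $\alpha=\ell=\infty$.

Suppose first that $p\nmid N$. Then $Z_p(s,\lambda)=(1-p^{-s})\sum_{k\geq0}\phi_k(\lambda)p^{-ks}$, where $\phi_k(\lambda)$ is the sum of $e_p(-\lambda\cdot x/p^k)$ over the $x\in\Lambda_p/p^k\Lambda_p$ with $p^k\mid Q(x)$. Detecting the congruence by additive characters and completing the square gives
$$\phi_k(\lambda)=\sum_{i=0}^{\min(k,\ell)}\epsilon_{p^{k-i}}^n\,p^{(k+i)n/2-k}\sum_{a\in(\Z/p^{k-i}\Z)^\times}\leg{a^n\Delta}{p}^{k-i}e_p\Big(-\frac{\overline{4a}\,Q(\lambda)}{p^{k+i}}\Big).$$
Hence $\phi_k(\lambda)\ll p^{kn/2+(n/2-1)\min(k,\ell)}$. The inner sum vanishes when $k+i\geq\alpha+2$, and (i) follows. If $\alpha\leq1$ then only $i=0$ occurs. The inner sum is then a Ramanujan sum if $kn$ is even and a quadratic Gauss sum if $kn$ is odd, and inserting their values for $k\leq2$ gives (ii). For $\lambda=0$ we get $Z_p(s,0)=1+p^{n-1-s}+O(p^{-3/2})$ when $\Re(s)\geq n$.

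Now let $p\mid N$, and write $Z_p(s,\lambda)=\sum_{k\geq-C}c_k(\lambda)p^{-ks}$. Define a Schwartz--Bruhat function $\Psi$ by $1_{\cC_p}(\xi\be+x+\xi'\bff)=\int_{\Q_p}\Psi(a,x,\xi')e_p(a\xi)\dd a$. Giving $\Lambda_p$ volume one and replacing $x$ by $p^{-k}x$, we have
$$c_k(\lambda)=p^{kn}\int_{\Q_p}\int_{W_p}\Psi(a,x,p^k)\,e_p\big(p^{-k}(aQ(x)-\lambda\cdot x)\big)\dd x\dd a .$$
This depends only on $\lambda$ modulo $p^{k+C}$. Put $b=a/p^k$, and split the outer integral at $|b|_p=C_1$ for a large constant $C_1$.

For $|b|_p\leq C_1$, the function $\Psi(a,x,p^k)e_p(bQ(x))$ runs through a finite set of Schwartz--Bruhat functions of $x$. So the inner integral is bounded, and it vanishes unless $k\leq\ell+C$. This range of $a$ has measure $O(p^{-k})$.

For $|b|_p>C_1$, complete the square, and take a fixed lattice under which $\Psi$ is periodic in $x$. If $C_1$ is large, $e_p(bQ(x))$ integrates to zero over each nonzero coset of this lattice. The inner integral therefore equals
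$$\gamma(b)\,|b|_p^{-n/2}\,\Psi\Big(a,\frac{\lambda}{2a},p^k\Big)\,e_p\Big(-\frac{Q(\lambda)}{4ap^k}\Big),$$
where $\gamma(b)$ depends only on the square class of $b$. This is supported on $p^{-\min(k,\ell)}\ll|a|_p\ll1$. All factors but the last are unchanged when $a$ is multiplied by an element of $1+p^C\Z_p$, so the integral over $a$ vanishes for $k>\alpha+C$.

Combining the two ranges, $c_k(\lambda)\ll p^{kn/2+(n/2-1)\min(k,\ell)}$, and $c_k(\lambda)=0$ for $k>\alpha+C$. This gives (i), and shows that $Z_p(s,0)$ converges for $\Re(s)>n-1$.

Comparing $Z(s,0)$ with $\zeta(s-n+1)$, we now see that $\rho=\prod_p(1-\frac1p)Z_p(n,0)$. By Plancherel's theorem on $W_p/\Lambda_p$, the integral in \eqref{e:planch} equals $\sum_xH_p(x)^{-n}=Z_p(n,0)$.
\end{proof}

For every $p$ define $Y_p(\lambda)$, which depends on $t$, by
\begin{equation}\label{e:Y}
\frac{Z_p(\frac n2+it,\lambda)}{1-p^{-n/2-it}}=Y_p(\lambda)\times\begin{cases}1-\chi_W(p)p^{-1-it}&n\text{ even},\\(1-p^{-1-2it})L_p(\frac12+it,\chi_{m^*})&n\text{ odd}.\end{cases}
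\end{equation}
It obeys the bound and the local constancy in (i). If $p\nmid N$ and $\alpha\leq1$ then $Y_p=1$ for odd $n$, and $Y_p=(1+\chi_W(p)p^{-it})^\alpha$ for even $n$. By (ii) and analytic continuation,
\begin{equation}\label{e:asq}
|a_t(\lambda)|^2=\cN^{-1}A(m)\prod_p|Y_p(\lambda)|^2,
\end{equation}
where
$$(\cN,A(m))=\begin{cases}\big(|\zeta(\frac n2+it)L(1+it,\chi_W)|^2,\ 1\big)&n\text{ even},\\ \big(|\zeta(\frac n2+it)\zeta(1+2it)|^2,\ |L(\frac12+it,\chi_{m^*})|^2\big)&n\text{ odd}.\end{cases}$$

\subsection{Crude bounds}
The map $q$ is a submersion on $\Omega_p\setminus p\Omega_p$, so this set has bounded local density, uniformly in $p$. By scaling, the vectors with a given $\ell$ have local density $O(p^{-\ell(n-2)})$. Hence
\begin{equation}\label{e:gbound}
\beta_p(|Y_p|^2;m)\ll(v_p(m)+1)^3.
\end{equation}
Similarly, $q(\lambda)=m$ has $O((m/d^2)^{n/2-1+\e})$ solutions in $d\Lambda^*$, and $\cN^{-1}\ll t^\e$. Together with Lemma \ref{l:sieve} this gives
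\begin{equation}\label{e:crude}
\sum_{q(\lambda)=m}|a_t(\lambda)|^2\ll(mt)^\e m^{n/2-1}A(m),\qquad \sum_{\substack{m\leq M\\k^2\mid m}}A(m)\ll(Mt)^\e\Big(\frac M{k^2}+\frac{\sqrt{Mt}}{k}\Big).
\end{equation}

\section{The second moment and its applications}\label{s:appl}
For $m\in\Z_p\setminus\{0\}$ put
$$k_p(u,m)=\begin{cases}(1-\frac1p)^{-1}|m|_p^u&n\text{ even},\\ L_p(\frac12+u+it,\chi_{m^*})L_p(\frac12+u-it,\chi_{m^*})\,|m/D_m|_p^u&n\text{ odd},\end{cases}$$
where $D_m$ is the conductor of $\chi_{m^*}$. This makes sense because $\chi_{m^*}(p)$ and $|D_m|_p$ depend only on the square class of $m$ in $\Q_p$. Note that
\begin{equation}\label{e:kbound}
k_p(u,m)\ll p^{v_p(m)/10}\qquad\text{for }|\Re(u)|\leq\tfrac1{10}.
\end{equation}
For $p\in\cP$ and $|u|\leq1/\log t$, the complex measure $k_p(u,q(\lambda))|Y_p(\lambda)|^2\dd\lambda$ on $\Omega_p$ has total mass $1+O(1/p)$ (see the proof of Lemma \ref{l:bias}). Let $\mu_{p,u}$ be its multiple of total mass one. The following theorem is proved in section \ref{s:calc}.

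\begin{Thm}\label{t:moment}
There is $\eta>0$ with the following property. Let $w$ be smooth and supported in $[\frac12,2]$, and let $t^{1.99}\leq M\leq t^{2.01}$. Let $R\leq\exp((\log t)^{9/10})$ be a product of distinct primes of $\cP$, and for $p\mid R$ let $F_p$ be a function on $\Omega_p/p\Omega_p$ with $|F_p|\leq1$. Then
$$M^{-n/2}\sum_{\lambda\in\Lambda^*}|a_t(\lambda)|^2w\Big(\frac{q(\lambda)}M\Big)\prod_{p\mid R}F_p(\lambda)=\Res_{u=0}\frac{B(u)(Mt^{\kappa-2})^u}{u^2}\prod_{p\mid R}\mu_{p,u}(F_p)+O(t^{-\eta}).$$
Here $B$ depends only on $t$ and $w$, is holomorphic on $|u|\leq1/\log t$, and satisfies there
$$B(u)=\rho V\int_{\R^n}w(q(\xi))\dd\xi+O\big(|u|(\log t)^{3/4}\big).$$
The implied constants depend on $w$ only through bounds for finitely many derivatives.
\end{Thm}

\subsection{Mean square of the coefficients}
Call a smooth function $w$ on $\R^+$ \emph{admissible} if it vanishes for large arguments and $(x\frac{\mathrm d}{\mathrm dx})^jw$ is bounded for every $j\geq0$.

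\begin{Prop}\label{p:mean}
For admissible $w$,
$$\sum_{\lambda\neq0}|a_t(\lambda)|^2w(|\lambda|/t)=\kappa\rho V\,t^n\log t\int_{\R^n}w(|\xi|)\dd\xi+O_w\big(t^n(\log t)^{3/4}\big).$$
\end{Prop}
\begin{proof}
Split the sum smoothly into dyadic ranges $q(\lambda)\asymp M\ll t^2$. By \eqref{e:crude}, the ranges with $M<t^{1.99}$ contribute $O(t^{n-1/100})$ to both sides. To the others apply Theorem \ref{t:moment} with $R=1$. The residue is
$$B(0)\log(Mt^{\kappa-2})+B'(0)=\kappa B(0)\log t+O\big((\log t)^{3/4}+|\log(M/t^2)|\big).$$
Multiply by $M^{n/2}$ and sum over $M$.
\end{proof}

\subsection{Shifted convolution sums}
For $p\in\cP$ let $x_p=\cos(t\log p)$, and define a function on $\Omega_p/p\Omega_p$ by
$$f_p(\lambda)=\begin{cases}\chi_W(p)\,x_p\,1_{p\mid q(\lambda)}&n\text{ even},\\ x_p\,p^{-1/2}\leg{q(\lambda)^*}{p}&n\text{ odd}.\end{cases}$$
Put $f_p^h(\lambda)=f_p(\lambda+h)$. The next lemma shows that these functions detect the bias of $\mu_{p,u}$, and that their translates do not.

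\begin{Lem}\label{l:bias}
Let $|u|\leq1/\log t$, and let $h\in\Lambda^*$ with $0<|h|\leq\log t$. Then
$$\sum_{p\in\cP}\mu_{p,u}(f_p)=\cL+O(1),\qquad\sum_{p\in\cP}\mu_{p,u}(f_p^h)=O(1).$$
Moreover, both $f=f_p$ and $f=f_p^h$ satisfy $\mu_{p,u}(f)\ll1/p$ and $\int f^2\dd|\mu_{p,u}|\ll1/p$.
\end{Lem}
\begin{proof}
Since $0<q(h)<p$, we have $h\notin p\Omega_p$. Let $(a,b)\not\equiv(0,0)\pmod p$. The average of $e_p((aq(\lambda)+bq(\lambda+h))/p)$ over $\Omega_p$ is zero if $p\mid a+b$, and has absolute value $p^{-n/2}$ otherwise. By Parseval's identity, the law of $q(\lambda)\bmod p$ is within $p^{(1-n)/2}$ of the uniform one in $\ell^1$. Likewise, the law of $(q(\lambda),q(\lambda+h))\bmod p$ is within $p^{1-n/2}$ of the uniform one. For $n\geq4$, Fourier inversion also shows that $p\mid q(\lambda)$ has probability $p^{-1}+O(p^{-2})$, and that $p$ divides both $q(\lambda)$ and $q(\lambda+h)$ with probability $O(p^{-2})$.

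By \eqref{e:gbound} and \eqref{e:kbound}, the set $\{\alpha\geq2\}$ contributes $O(p^{-3/2})$ to all the integrals in question. Off this set,
$$k_p(u,q(\lambda))|Y_p(\lambda)|^2=O(1/p)+\begin{cases}1+2p^{-u}f_p(\lambda)&n\text{ odd},\\ 1&n\text{ even},\ \alpha=0,\\ p^{-u}(2+2\chi_W(p)x_p)&n\text{ even},\ \alpha=1.\end{cases}$$
So the total mass is $1+O(1/p)$, and the bound on $\int f^2\dd|\mu_{p,u}|$ holds. Up to errors $O(p^{-3/2})$, we also find
$$\big(\mu_{p,u}(f_p),\ \mu_{p,u}(f_p^h)\big)=\begin{cases}\big(2x_p^2p^{-1-u},\ 0\big)&n\text{ odd},\\ \big(2(x_p^2+\chi_W(p)x_p)p^{-1-u},\ \chi_W(p)x_pp^{-1}\big)&n\text{ even}.\end{cases}$$
Finally, $\sum_{p\in\cP}|p^{-u}-1|/p\ll1$, and the lemma follows from \eqref{e:primes}.
\end{proof}

Let $S=\sum_{p\in\cP}f_p$, and let $\cB=\{\lambda\in\Lambda^*:S(\lambda)>\cL/2\}$. Define
$$\mathcal E_h=\{\lambda\in\Lambda^*:\lambda\notin\cB\ \text{ or }\ \lambda+h\in\cB\}.$$
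For every $\lambda$, either $\lambda$ or $\lambda+h$ lies in $\mathcal E_h$. By Cauchy--Schwarz, any numbers $b_\lambda\geq0$ therefore satisfy
\begin{equation}\label{e:CS}
\sum_\lambda b_\lambda b_{\lambda+h}\leq2\Big(\sum_{\lambda\in\mathcal E_h}b_\lambda^2\Big)^{1/2}\Big(\sum_\lambda b_\lambda^2\Big)^{1/2}.
\end{equation}

\begin{Prop}\label{p:sing}
There is $0<\delta<\frac14$ such that for fixed $X>0$ and all $0<|h|\leq\log t$,
$$\sum_{\lambda\in\mathcal E_h,\ |\lambda|\leq Xt}|a_t(\lambda)|^2\ll_Xt^n(\log t)^{1-2\delta}.$$
\end{Prop}
\begin{proof}
Let $S'(\lambda)$ denote either $S(\lambda)-\cL$ or $S(\lambda+h)$. It suffices to bound the sum over those $\lambda$ with $|S'(\lambda)|\geq\cL/2$. Let $\mu_u=\prod_{p\in\cP}\mu_{p,u}$. For complex $|\theta|\leq1$ and $f\in\{f_p,f_p^h\}$, Lemma \ref{l:bias} gives
$$|\mu_{p,u}(e^{\theta f})|=|1+\theta\mu_{p,u}(f)+O(|\theta|^2/p)|\leq\exp\big(\Re(\theta\mu_{p,u}(f))+C|\theta|^2/p\big).$$
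Multiplying over $p$ and using the lemma again, we get $\mu_u(e^{\theta S'})\ll e^{C|\theta|^2\cL}$. Fix a small $\theta_0>0$ and put $k=\lfloor\theta_0\cL/12\rfloor$. Cauchy's estimate on the circle $|\theta|=\theta_0$ gives
$$\mu_u\big((2S'/\cL)^{2k}\big)\ll\Big(\frac{4k}{\theta_0\cL}\Big)^{2k}e^{C\theta_0^2\cL}\ll e^{-(\theta_0/6-C\theta_0^2)\cL}\ll(\log t)^{-2\delta}$$
for some $\delta>0$, uniformly in $|u|\leq1/\log t$.

Expanding the power writes $(2S'/\cL)^{2k}$ as a linear combination of products $\prod_{p\mid R}F_p$ with $|F_p|\leq1$. The absolute values of the coefficients sum to $O(t^\e)$, and $\log R\leq2k(\log t)^{7/8}\leq(\log t)^{9/10}$. So Theorem \ref{t:moment} applies to each product. Adding the results and computing the residue on the circle $|u|=1/\log t$, we obtain
$$\sum_\lambda|a_t(\lambda)|^2w(q(\lambda)/M)\,(2S'(\lambda)/\cL)^{2k}\ll M^{n/2}(\log t)^{1-2\delta}.$$
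Now take $w\geq 0$ from a dyadic partition of unity and sum over $t^{1.99}\leq M\ll t^2$. Smaller $M$ are handled by \eqref{e:crude}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:shift}]
The first estimate follows from Proposition \ref{p:mean}. The second follows from Propositions \ref{p:mean} and \ref{p:sing} together with \eqref{e:CS}, applied to $b_\lambda=|a_t(\lambda)|1_{|\lambda|\leq2t}$.
\end{proof}

\subsection{Equidistribution}
We first transfer these estimates to the functions $E_{t,\lambda}$.

\begin{Lem}\label{l:arch}
Let $\vartheta\in C_c^\infty(\R^+)$ and $I_\lambda=\int_0^\infty\vartheta(y)|E_{t,\lambda}(y)|^2y^{-n-1}\dd y$. Then
$$\sum_{\lambda\in\Lambda^*}I_\lambda=\kappa\,\omega\,\tilde\vartheta(-n)\log t+O_\vartheta\big((\log t)^{3/4}\big).$$
If $\vartheta\geq0$, then also
$$\sum_{h\in\Lambda^*\setminus\{0\}}|h|^{-n-1}\sum_{\lambda\in\Lambda^*}(I_\lambda I_{\lambda+h})^{1/2}\ll_\vartheta(\log t)^{1-\delta}.$$
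\end{Lem}
\begin{proof}
On a fixed line $\Re(s)=\sigma>0$ we have
$$\int_0^\infty K_{it}(y)^2y^{s-1}\dd y=2^{s-3}\frac{\G(\frac s2)^2}{\G(s)}\G(\tfrac s2+it)\G(\tfrac s2-it).$$
By Stirling's formula, $\G(\frac s2+it)\G(\frac s2-it)/|\G(\frac n2+it)|^2=t^{s-n}\big(1+O((1+|s|)^C/t)\big)$. Mellin inversion and \eqref{e:fourier} then give, for $\lambda\neq0$,
\begin{equation}\label{e:I}
I_\lambda=\frac{4\pi^n}{V^2t^n}|a_t(\lambda)|^2\Big(w(|\lambda|/t)+O\big(t^{-1}(|\lambda|/t)^{-\sigma}\big)\Big),
\end{equation}
where
$$\tilde w(s)=\frac{\G(\frac s2)^2}{8\pi^s\G(s)}\tilde\vartheta(-s),\qquad\text{that is,}\qquad w(r)=\frac12\int_0^1\vartheta\Big(\frac{x}{2\pi r}\Big)\frac{\mathrm dx}{x\sqrt{1-x^2}}.$$
The second expression shows that $w$ is admissible. Take $\sigma=\frac12$ for $|\lambda|\leq t$ and $\sigma=n+1$ otherwise. By \eqref{e:crude}, the errors in \eqref{e:I} then sum to $O(1)$, and $I_0=O(1)$ as well. Since
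$$\int_{\R^n}w(|\xi|)\dd\xi=\frac{2\pi^{n/2}}{\G(\frac n2)}\tilde w(n)=\frac{\G(\frac n2)}{4\pi^{n/2}\G(n)}\tilde\vartheta(-n),$$
the first claim follows from Proposition \ref{p:mean} and \eqref{e:omega}.

For $0<|h|\leq\log t$, Proposition \ref{p:sing} and \eqref{e:I} give $\sum_{\lambda\in\mathcal E_h}I_\lambda\ll(\log t)^{1-2\delta}$. So by \eqref{e:CS} the inner sum in the second claim is $O((\log t)^{1-\delta})$. For $|h|>\log t$ it is $O(\log t)$ by Cauchy--Schwarz, and these $h$ contribute $O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By a partition of unity, $\phi(z)=\sum_{\gamma\in\G}f(\gamma z)$ for some $f\in C_c^\infty(\bH^{n+1})$. Put $f_h(y)=\int_{\R^n}f(x,y)e(-h\cdot x)\dd x$. After unfolding, the integral in the theorem equals
$$\sum_{h,\lambda\in\Lambda^*}\int_0^\infty f_h(y)E_{t,\lambda}(y)\overline{E_{t,\lambda+h}(y)}\,\frac{\mathrm dy}{y^{n+1}}.$$
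The terms with $h=0$ give the main term, by the first part of Lemma \ref{l:arch} and the identity $\tilde f_0(-n)=\int\phi\dd\mu$. For $h\neq0$ we have $|f_h(y)|\leq|h|^{-n-1}\vartheta(y)$ for a suitable $\vartheta\in C_c^\infty(\R^+)$. Cauchy--Schwarz in $y$ and the second part of the lemma complete the proof.
\end{proof}

\subsection{Microlocal limits}
\begin{proof}[Proof of Theorem \ref{t:micro}]
By Theorem \ref{t:main}, the functions $E_t/\sqrt{\log t}$ are locally bounded in $L^2$. So semiclassical measures exist, are carried by the unit cotangent bundle \cite[Chapter 5]{Zwo12}, and project to $\kappa\omega\mu$. Lift one of them to a $\G$-invariant measure $\mathfrak m$ on $S^*\bH^{n+1}$.

Let $\sigma(x,y,\xi,\xi')$ be a compactly supported symbol on $T^*\bH^{n+1}$, and let $\sigma_h=\int\sigma\,e(-h\cdot x)\dd x$. Let $\vartheta\in C_c^\infty(\R^+)$ be real, with $\vartheta(y)=1$ near the support of $\sigma$. For the standard quantization in the coordinates $(x,y)$,
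$$\langle\mathrm{Op}_{1/t}(\sigma)\vartheta E_t,\vartheta E_t\rangle=\sum_{h,\lambda\in\Lambda^*}\big\langle\mathrm{Op}_{1/t}\big(\sigma_h(y,\tfrac{2\pi\lambda}t,\xi')\big)\vartheta E_{t,\lambda},\ \vartheta E_{t,\lambda+h}\big\rangle ,$$
where the operators on the right act in $y$ alone. For $h\neq0$ their norms are $O(|h|^{-n-1})$, by the Calder\'on--Vaillancourt theorem. By Lemma \ref{l:arch} these terms contribute $o(\log t)$. Hence $\mathfrak m(\sigma)$ depends only on $\sigma_0$.

It follows that $\mathfrak m$ is invariant under the group of all translations in $x$. This group and its conjugate by an element of $\G$ that moves $\be$ generate $\SO_Q^+(\R)$, which is transitive on $S^*\bH^{n+1}$. So $\mathfrak m$ is a multiple of the Liouville measure, and its projection determines the multiple.
\end{proof}

\section{Calculation of the second moment}\label{s:calc}
It remains to prove Theorem \ref{t:moment}. Put $F_p=1$ for $p\nmid R$, and note that $R^C\ll t^\e$. Let $K=t^{\eta_0}$, where $\eta_0>0$ is small and will be chosen at the end. We write $w_1(x)=x^{n/2-1}w(x)$ and
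$$g_p(m)=\beta_p(|Y_p|^2F_p;m),\qquad g(m)=\prod_pg_p(m).$$

\subsection{A preliminary reduction}
Write each $m\geq1$ as $m=\nu m'$, where $m'$ is the product of the primes $p\nmid NR$ with $v_p(m)=1$. Thus $\nu$ is a divisor of $NR$ times a square-full number, and it takes $O(x^{1/2}t^\e)$ values up to $x$. To each $\nu$ we attach the modulus $r=(NR\nu)^{c}$, where $c$ is a large fixed integer.

For $p\mid r$ we have $v_p(r)\geq v_p(\nu)+c$. So by Lemma \ref{l:local} the function $G_p=|Y_p|^2F_p1_{\alpha=v_p(\nu)}$ is periodic modulo $r$. Scaling $\lambda$ by units close to $1$ shows that $g_p(\nu m')$ depends only on $m'\bmod r$, and the same is true of $k_p(u,\nu m')$. For $p\nmid r$ the function $Y_p$ is constant on the set $q(\lambda)=m$, so $g_p(m)=|Y_p|^2\beta_p(1;m)$.

If $\nu>K$ then $m$ is divisible by some $k^2$ with $k\geq(K/NR)^{1/3}$, and we discard such $m$ using \eqref{e:crude}. If $\nu\leq K$, we insert \eqref{e:asq} and apply Lemma \ref{l:rep} to $\prod_{p\mid r}G_p$, which is $O(r^C)$. The resulting errors are summed with \eqref{e:crude}. The left side of the formula in Theorem \ref{t:moment} thus equals
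\begin{equation}\label{e:reduce}
\frac{c_0}{\cN M}\sum_{\nu\leq K}T_\nu+O\big(t^\e(K^{-1/3}+K^Ct^{-1/11})\big),\qquad T_\nu=\sum_{m'}A(\nu m')g(\nu m')w_1\Big(\frac{\nu m'}M\Big),
\end{equation}
where $m'$ runs over the square-free integers prime to $r$.

\subsection{The Euler product of the main term}
For $0<\Re(u)\leq\frac1{10}$ define
$$J_\nu(u)=\prod_{p\mid r}\int_{v_p(m)=v_p(\nu)}k_p(u,m)g_p(m)\dd m\ \prod_{p\nmid r}\int_{v_p(m)\leq1}k_p(u,m)g_p(m)\dd m ,$$
the integrals being over subsets of $\Z_p$. Put
$$\cZ(u)=\begin{cases}\zeta(1+u)^2L(1+u+it,\chi_W)L(1+u-it,\chi_W)&n\text{ even},\\ \zeta(1+2u)\zeta(1+2u+2it)\zeta(1+2u-2it)&n\text{ odd},\end{cases}$$
and $\tau_t(a)=\sum_{a_1a_2=a}(a_1/a_2)^{it}$.

\begin{Lem}\label{l:euler}
We have $J_\nu=\cZ U_\nu$, where $U_\nu$ is holomorphic on $|\Re(u)|\leq\frac1{10}$ and is $O((t\nu)^\e\nu^{-9/10})$ there. Moreover, for $|u|\leq1/\log t$,
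$$\sum_\nu U_\nu(u)=U(u)\prod_{p\mid R}\mu_{p,u}(F_p),$$
where $U$ does not depend on $R$ or on the $F_p$, is holomorphic and $O(1)$ on $|u|\leq\frac1{10}$, and satisfies $U(0)=\rho|\zeta(\frac n2+it)|^2$.
\end{Lem}
\begin{proof}
Let $p\nmid r$. For even $n$, by \eqref{e:beta}, the factor of $J_\nu$ at $p$ is
\begin{equation}\label{e:Jeven}
g_p(1)+g_p(p)p^{-1-u}=1+\big(2+\chi_W(p)(p^{it}+p^{-it})\big)p^{-1-u}+O(p^{-3/2}).
\end{equation}
For odd $n$, the symbol $\chi_{m^*}(p)$ takes each sign on half of the units, and it vanishes when $v_p(m)=1$. So the factor is
\begin{equation}\label{e:Jodd}
(1-p^{1-n})\bigg(1-\frac1{p^2}+\Big(1-\frac1p\Big)\sum_{\substack{i,j\geq0\\ i+j>0\text{ even}}}\frac{\tau_t(p^i)}{p^{i(1/2+u)+j(n-1)/2}}\bigg)=1+\frac{\tau_t(p^2)}{p^{1+2u}}+O(p^{-5/4}).
\end{equation}
In both cases this is $\cZ_p(u)(1+O(p^{-5/4}))$. For $p\mid r$ the factor is $\ll(v_p(\nu)+1)^3p^{-9v_p(\nu)/10}$, by \eqref{e:gbound} and \eqref{e:kbound}. This proves the first claim.

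Summing over $\nu$ extends each integral to all of $\Z_p$. By the definition of $\beta_p$, the second claim therefore holds with
$$U(u)=\prod_p\cZ_p(u)^{-1}\int_{\Omega_p}k_p(u,q(\lambda))|Y_p(\lambda)|^2\dd\lambda ,$$
a product whose factors are $1+O(p^{-5/4})$. For either parity of $n$, \eqref{e:Y} gives
$$\cZ_p(0)^{-1}k_p(0,q(\lambda))|Y_p(\lambda)|^2=\Big(1-\frac1p\Big)\frac{|Z_p(\frac n2+it,\lambda)|^2}{|1-p^{-n/2-it}|^2}.$$
The value of $U(0)$ now follows from \eqref{e:planch}.
\end{proof}

Put $\mathfrak g(u)=1$ for even $n$. For odd $n$ put
$$\mathfrak g(u)=\frac{2e^{u^2}}{u\,\pi^u}\,\frac{\G(\frac{\mathfrak a+u+it}2)\G(\frac{\mathfrak a+u-it}2)}{|\G(\frac{\mathfrak a+it}2)|^2},$$
where $\mathfrak a=\frac12$ or $\frac32$ according as $n\equiv1$ or $3\pmod4$. In the odd case Stirling's formula gives $u\mathfrak g(u)\ll t^{\Re(u)}e^{-|u|^2/2}$ for $-\frac1{10}\leq\Re(u)\leq3$. The next two subsections prove the following.

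\begin{Prop}\label{p:T}
For $\nu\leq K$,
$$T_\nu=\Res_{u=0}J_\nu(u)\mathfrak g(u)\tilde w_1(1+u)M^{1+u}+O\big(Mt^\e(K^{-2}+K^Ct^{-1/50})\big).$$
\end{Prop}

\subsection{The case of even $n$}
Expand $\prod_{p\mid r}g_p(\nu m')=\sum_{\psi\bmod r}c_\psi\psi(m')$ in Dirichlet characters, so that $c_\psi\ll t^\e$. By Mellin inversion,
$$T_\nu=\sum_\psi\frac{c_\psi}{2\pi i}\int_{(1/10)}\tilde w_1(1+u)\Big(\frac M\nu\Big)^{1+u}\prod_{p\nmid r}\big(g_p(1)+\psi(p)g_p(p)p^{-1-u}\big)\dd u .$$
As in \eqref{e:Jeven}, the product equals
$$L(1+u,\psi)^2L(1+u+it,\psi\chi_W)L(1+u-it,\psi\chi_W)$$
times a function that is holomorphic and bounded for $\Re(u)\geq-\frac1{10}$. Move the contour to $\Re(u)=-\frac1{10}$. By the convexity bound, the new integrals total $O(K^CM^{9/10}t^{1/10+\e})$, which is acceptable. Poles at $u=\pm it$ are negligible because $\tilde w_1$ decays rapidly. Only the principal character has a pole at $u=0$. Its coefficient $c_\psi$ is the average of $\prod_{p\mid r}g_p(\nu m')$ over $m'\in(\Z/r\Z)^\times$, so its integrand is exactly $J_\nu(u)\tilde w_1(1+u)M^{1+u}$. This proves Proposition \ref{p:T} for even $n$.

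\subsection{The case of odd $n$}
We follow the Poisson summation method of Soundararajan \cite{Sou00}, keeping track of the dependence on $t$. Split $T_\nu$ according to the class $m_0\in(\Z/r\Z)^\times$ of $m'$, and write $m=\nu m'$. By \eqref{e:beta},
$$g(m)=\gamma\sum_{\gcd(b,r)=1}\leg{m^*}{b}b^{-(n-1)/2},\qquad \gamma=\prod_{p\mid r}g_p(m)\prod_{p\nmid r}(1-p^{1-n})\ll t^\e .$$
The product of the completed $L$-functions of $\chi_{m^*}$ at $\frac12+u+it$ and $\frac12+u-it$ is entire and even in $u$. This gives the approximate functional equation
\begin{equation}\label{e:afe}
A(m)=\frac1{2\pi i}\int_{(3)}k_r(u)\,m^u\,\mathfrak g(u)\sum_{\gcd(a,r)=1}\leg{m^*}{a}\frac{\tau_t(a)}{a^{1/2+u}}\dd u,\qquad k_r(u)=\prod_{p\mid r}k_p(u,m).
\end{equation}
Both $\gamma$ and $k_r(u)$ depend only on $\nu$ and $m_0$.

\subsubsection{Truncation}
Let $Y=t^{4/5}$. By \eqref{e:burgess} and partial summation, the terms $b>Y$ contribute $\ll K^CY^{-1/2}M^{3/16+\e}\ll K^Ct^{-1/50}$ to $g(m)$. By \eqref{e:crude} we may drop them. The remaining sum over $b$ is $O(\log t)$.

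Next, use the right side of \eqref{e:afe} to extend the summand to all $m'\equiv m_0\pmod r$, and detect square-free $m'$ by $\sum_{k^2\mid m'}\mu(k)$, where $\mu(k)$ is the M\"obius function. To bound the terms with $k>K^2$, move the contour in \eqref{e:afe} to $\Re(u)=\e$. If $m^*$ is a square we cross poles with $|\Im(u)|=t$, which are negligible. On the new line the sum over $a$ is $\ll t^\e|L(\frac12+u+it,\chi_{m^*})L(\frac12+u-it,\chi_{m^*})|$. By Lemma \ref{l:sieve} these terms, summed over all $m_0$, contribute
$$\ll t^\e\sum_{K^2<k\leq\sqrt{2M}}\Big(\frac M{k^2}+\frac{\sqrt{Mt}}k\Big)\ll Mt^\e(K^{-2}+t^{-1/3}).$$

For $k\leq K^2$ prime to $r$, write $m'=k^2x$ and $X=M/(\nu k^2)$. Only $a$ and $b$ prime to $rk$ occur. We apply \eqref{e:poisson} to the sum over $x$, with $c=ab$ and with $f(x)=f_u(x):=x^uw_1(x)$.

\subsubsection{The zero frequency}
The terms with $j=0$ give
$$\sum_{m_0}\frac{\gamma}{\nu r}\,\frac1{2\pi i}\int_{(3)}k_r(u)\mathfrak g(u)\tilde w_1(1+u)M^{1+u}\sum_{\substack{k\leq K^2\\ \gcd(k,r)=1}}\frac{\mu(k)}{k^2}\sum_{\substack{ab=\square,\ b\leq Y\\ \gcd(ab,rk)=1}}\frac{\varphi(ab)}{ab}\frac{\tau_t(a)}{a^{1/2+u}b^{(n-1)/2}}\dd u .$$
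Move to $\Re(u)=\e$. Writing $a=da_1^2$ and $b=db_1^2$ with $d$ square-free, we see that the sums converge absolutely there. We also see that removing the conditions $k\leq K^2$ and $b\leq Y$ costs $O(Mt^\e(K^{-2}+Y^{-1/2}))$.

The completed sum over $k,a,b$ is an Euler product. Its factor at $p\nmid r$, multiplied by the factor $1-p^{1-n}$ of $\gamma$, is the left side of \eqref{e:Jodd}. The sum over $m_0$ of $(\nu r)^{-1}\prod_{p\mid r}k_pg_p$ is the product of the factors of $J_\nu$ at $p\mid r$. So the zero frequency gives
$$\frac1{2\pi i}\int_{(\e)}J_\nu(u)\mathfrak g(u)\tilde w_1(1+u)M^{1+u}\dd u .$$
Now move to $\Re(u)=-\frac1{10}$ using Lemma \ref{l:euler}. The poles at $u=\pm it$ are negligible. By the convexity bound for $\zeta$, the new integral is $\ll M(Mt)^{-1/10}t^{1/5+\e}\ll Mt^{-1/11}$. What remains is the residue in Proposition \ref{p:T}.

\subsubsection{The nonzero frequencies}
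Fix $m_0$ and $k$, at the cost of a factor $K^Ct^\e$. The factor $\epsilon_c\leg{r\nu^*}{c}e(jx_0\bar c/r)$ depends only on $c\bmod r$, and we expand it in characters $\psi$ modulo $r$. The coefficients have absolute value at most one, so we may also fix $\psi$. For $\xi>0$ write
$$\hat f_u(\pm\xi)=\frac1{2\pi i}\int_{(3/2)}f^\pm(u,s)\xi^{-s}\dd s.$$
The functions $f^\pm$ are entire in $u$ and holomorphic in $\Re(s)>0$. On vertical strips they decay rapidly in $s$ and grow at most polynomially in $u$. It remains to bound
\begin{equation}\label{e:dual}
M\sum_{j\neq0}\sum_{b\leq Y}b^{-3/2}\bigg|\int_{(3/2)}\int_{(3)}k_r(u)\mathfrak g(u)M^uf^\pm(u,s)\Big(\frac{rb}{|j|X}\Big)^sD_{j,b}(1+u-s)\dd u\dd s\bigg| ,
\end{equation}
where $\pm$ is the sign of $j$, the integer $b$ is prime to $rk$, and
$$D_{j,b}(z)=\sum_{\gcd(a,rk)=1}\frac{G_j(ab)}{\sqrt{ab}}\,\frac{\tau_t(a)\psi(a)}{a^z}.$$

This series has an Euler product. By \eqref{e:gauss}, its factor at $p\nmid jbrk$ is $1+\tau_t(p)\psi(p)\chi_j(p)p^{-z}$. At any other prime the factor is a polynomial in $p^{-z}$, bounded by $(v_p(j)+2)^2p^{\min(v_p(j),v_p(b))/2}$ for $\Re(z)\geq\frac12$. Hence $D_{j,b}(z)$ equals
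$$L(z+it,\psi\chi_j)L(z-it,\psi\chi_j)$$
times a function that is holomorphic for $\Re(z)>\frac12$. For $\Re(z)\geq\frac12+\e$ that function is $\ll(|j|t)^{\e/2}\gcd(j,b)^{1/2}$.

We move the contours in \eqref{e:dual} to
$$(\Re(s),\Re(u))=\begin{cases}(\frac12+\e,\ 2\e)&|j|\leq t,\\ (1+\e,\ \frac12+2\e)&|j|>t,\end{cases}$$
so that $\Re(1+u-s)=\frac12+\e$ in both cases. The only poles crossed have $|\Im(u-s)|=t$, and these are negligible by the decay of $\mathfrak g$ and $f^\pm$. We sum over $b$ first, using
$$\sum_{b\leq Y}\frac{\gcd(j,b)^{1/2}}{b}\ll d(|j|)\log Y,\qquad\sum_{b\leq Y}\frac{\gcd(j,b)^{1/2}}{b^{1/2}}\ll d(|j|)Y^{1/2},$$
where $d$ is the divisor function. We then apply Cauchy--Schwarz and Lemma \ref{l:sieve} to each dyadic range $|j|\asymp J$. The terms with $|j|\leq t$ contribute
$$\ll K^Ct^\e M^{1/2}\max_{J\leq t}\frac{J+\sqrt{Jt}}{J^{1/2}}\ll K^Ct^\e\sqrt{Mt}.$$
The terms with $|j|>t$ contribute
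$$\ll K^Ct^\e\sqrt{MtY}\sum_{\substack{J\geq t\\ \text{dyadic}}}\frac{J+\sqrt{Jt}}{J^{1+\e/4}}\ll K^Ct^\e\sqrt{MtY}.$$
Since $\sqrt{tY/M}\leq t^{-0.095}$, both bounds are acceptable. This proves Proposition \ref{p:T} for odd $n$.

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Theorem \ref{t:moment}]
Insert Proposition \ref{p:T} into \eqref{e:reduce}, and write each residue as an integral over $|u|=1/\log t$. On this circle $\cZ(u)\mathfrak g(u)M^u\ll t^\e$. By Lemma \ref{l:euler} we have $\sum_{\nu>K}|U_\nu(u)|\ll t^\e K^{-1/3}$, so we may complete the sum over $\nu$. The same lemma then gives the main term of the theorem, with
$$B(u)=c_0\,\cN^{-1}u^2\cZ(u)\,\mathfrak g(u)\,t^{-(\kappa-2)u}\,U(u)\,\tilde w_1(1+u).$$
The total error is $O(t^\e(K^{-1/3}+K^Ct^{-1/50}))$. This is $O(t^{-\eta})$ for some $\eta>0$ once $\eta_0$ is small enough.

It remains to estimate $B$. For even $n$ we have $u^2\zeta(1+u)^2=1+O(|u|)$, and for odd $n$ we have $u^2\zeta(1+2u)\mathfrak g(u)t^{-u}=1+O(|u|)$. By \eqref{e:VK}, for $|u|\leq1/\log t$ each of the other two factors of $\cZ(u)$ equals its value at $u=0$ times $1+O(|u|(\log t)^{3/4})$. The product of these two values with $U(0)$ is $\rho\cN$. Therefore
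$$B(u)=c_0\rho\,\tilde w_1(1)+O\big(|u|(\log t)^{3/4}\big),$$
and $c_0\tilde w_1(1)=V\int_{\R^n}w(q(\xi))\dd\xi$ by the definition of $c_0$.
\end{proof}

\begin{thebibliography}{BELP21}

\bibitem[BELP21]{BELP21} H. M. Bui, N. Evans, S. Lester and K. Pratt. Weighted central limit theorems for central values of $L$-functions. arXiv:2109.06829.

\bibitem[BH08]{BH08} V. Blomer and G. Harcos. Hybrid bounds for twisted $L$-functions. \emph{J. Reine Angew. Math.} 621 (2008), 53--79. Addendum, 694 (2014), 241--244.

\bibitem[Bur63]{Bur63} D. A. Burgess. On character sums and $L$-series. II. \emph{Proc. London Math. Soc.} 13 (1963), 524--536.

\bibitem[dFST26]{dFST26} A. de Faveri and Z. Shem-Tov. Mass equidistribution for lifts on hyperbolic $4$-manifolds. arXiv:2603.01817.

\bibitem[Faz19]{Faz19} A. Fazzari. A weighted central limit theorem for $\log|\zeta(1/2+it)|$. arXiv:1912.08127.

\bibitem[HB95]{HB95} D. R. Heath-Brown. A mean value estimate for real character sums. \emph{Acta Arith.} 72 (1995), 235--275.

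\bibitem[Hol10]{Hol10} R. Holowinsky. Sieving for mass equidistribution. \emph{Ann. of Math.} 172 (2010), 1499--1516.

\bibitem[Jak94]{Jak94} D. Jakobson. Quantum unique ergodicity for Eisenstein series on $\mathrm{PSL}_2(\Z)\bk\mathrm{PSL}_2(\R)$. \emph{Ann. Inst. Fourier} 44 (1994), 1477--1504.

\bibitem[JLS24]{JLS24} J. J\"a\"asaari, S. Lester and A. Saha. Mass equidistribution for Saito--Kurokawa lifts. \emph{Geom. Funct. Anal.} 34 (2024).

\bibitem[Kak48]{Kak48} S. Kakutani. On equivalence of infinite product measures. \emph{Ann. of Math.} 49 (1948), 214--224.

\bibitem[Kha24]{Kha24} T. Khale. An explicit Vinogradov--Korobov zero-free region for Dirichlet $L$-functions. \emph{Q. J. Math.} 75 (2024).

\bibitem[KL26]{KL26} D. Kim and Y. Lee. Quantum ergodicity of Eisenstein series for Bianchi groups. arXiv:2603.16518.

\bibitem[Koy00]{Koy00} S. Koyama. Quantum ergodicity of Eisenstein series for arithmetic $3$-manifolds. \emph{Comm. Math. Phys.} 215 (2000), 477--486.

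\bibitem[KY23]{KY23} D. Kelmer and S. Yu. Fourier expansion of light-cone Eisenstein series. \emph{J. Lond. Math. Soc.} 108 (2023).

\bibitem[Lin06]{Lin06} E. Lindenstrauss. Invariant measures and arithmetic quantum unique ergodicity. \emph{Ann. of Math.} 163 (2006), 165--219.

\bibitem[LR20]{LR20} S. Lester and M. Radziwi\l\l. Quantum unique ergodicity for half-integral weight automorphic forms. \emph{Duke Math. J.} 169 (2020), 279--351.

\bibitem[LS95]{LS95} W. Luo and P. Sarnak. Quantum ergodicity of eigenfunctions on $\mathrm{PSL}_2(\Z)\bk\bH^2$. \emph{Publ. Math. IH\'ES} 81 (1995), 207--237.

\bibitem[PS01]{PS01} Y. Petridis and P. Sarnak. Quantum unique ergodicity for $\SL_2(\mathcal O)\bk\bH^3$ and estimates for $L$-functions. \emph{J. Evol. Equ.} 1 (2001), 277--290.

\bibitem[RS94]{RS94} Z. Rudnick and P. Sarnak. The behaviour of eigenstates of arithmetic hyperbolic manifolds. \emph{Comm. Math. Phys.} 161 (1994), 195--213.

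\bibitem[Shi04]{Shi04} G. Shimura. Inhomogeneous quadratic forms and triangular numbers. \emph{Amer. J. Math.} 126 (2004), 191--214.

\bibitem[S\"od12]{Sod12} A. S\"odergren. On the uniform equidistribution of closed horospheres in hyperbolic manifolds. \emph{Proc. Lond. Math. Soc.} 105 (2012), 225--280.

\bibitem[Sou00]{Sou00} K. Soundararajan. Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$. \emph{Ann. of Math.} 152 (2000), 447--488.

\bibitem[Tru11]{Tru11} J. L. Truelsen. Quantum unique ergodicity of Eisenstein series on the Hilbert modular group over a totally real field. \emph{Forum Math.} 23 (2011), 891--931.

\bibitem[vdB49]{vdB49} F. van der Blij. On the theory of quadratic forms. \emph{Ann. of Math.} 50 (1949), 875--883.

\bibitem[Zha19]{Zha19} L. Zhang. Quantum unique ergodicity of degenerate Eisenstein series on $\mathrm{GL}(n)$. \emph{Comm. Math. Phys.} 369 (2019), 1--48.

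\bibitem[Zwo12]{Zwo12} M. Zworski. \emph{Semiclassical analysis}. Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.

\end{thebibliography}
\end{document}
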